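# Normal subgroups of anisotropic orthogonal and unitary groups over arbitrary fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be the commutator subgroup of the orthogonal group of an anisotropic quadratic form, or the special unitary group of an anisotropic hermitian form, over any field of characteristic not 2. Apart from the usual low-dimensional exceptions, we prove that $G$ is simple modulo its centre if and only if the form becomes isotropic over the henselization of every nontrivial valuation. More generally, every noncentral normal subgroup of $G$ contains an elementary congruence subgroup. The same simplicity criterion follows for norm-one groups of quaternion algebras and for automorphism groups of octonion algebras.

## 1. Introduction

Throughout, $k$ is a field of characteristic $\neq 2$, and valuations are Krull valuations of arbitrary rank. We consider two cases.

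* **(O)** $F=k$, and $h$ is an anisotropic symmetric bilinear form on a $k$-space $V$ of dimension $d\ge3$. If $d=4$, we assume that $\det h$ is not a square, since otherwise the algebraic group is not almost simple over $k$. We put $G=\Omega(V)=[O(V),O(V)]$.
* **(U)** $F=K$ is a quadratic field extension of $k$, and $h$ is an anisotropic hermitian form, linear in the second variable, on a $K$-space $V$ of dimension $d\ge2$. We put $G=SU(V)$.

In both cases $q(x)=h(x,x)$ is an anisotropic quadratic form over $k$, with bilinear form $(x,y)=\frac12(h(x,y)+h(y,x))$. The field $k$ is necessarily infinite.

### Previous results

For *isotropic* forms over infinite fields, these groups are simple modulo the centre (Dickson and Dieudonné [6]; in general, Tits [17]). The proofs use unipotent elements, which anisotropic forms lack. Dieudonné and Artin [1, Ch. V, §3] observed that valuations can produce infinite chains of normal subgroups in the anisotropic case. Kramer and Stroppel [10, §8] meet this obstacle in their study of exceptional isomorphisms. They call these groups "notoriously difficult" and leave the hermitian case open.

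Positive results have required special fields.

* Over number fields, Kneser [9] proved simplicity in case (O) for $d\ge5$ and conjectured a local criterion for $d=3$. Margulis [11] proved that conjecture, using his normal subgroup theorem for lattices and work of Platonov and Rapinchuk. See [4, §3], and see [13, Ch. 9] for unitary groups and $G_2$.
* These results are cases of the Margulis–Platonov conjecture over global fields. See [15] for inner forms of type $A$. A proof for all groups over number fields has recently been announced; see [18, Remark B.4.3].
* Local fields were studied by Johnson [8] and others, and pythagorean fields by Bröcker [3].

Over arbitrary fields, the main result I know concerns only subgroups of finite index. Rapinchuk, Segev and Seitz [14] proved that finite quotients of the multiplicative group of a finite-dimensional division algebra are solvable. To my knowledge, no simplicity criterion over arbitrary fields was known, even for $d=3$.

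### New results

For nonzero $x,y\in V$ put
$$\theta(x,y)=\frac{4(x,y)^2}{q(x)q(y)}.$$
Let $A=A(q)$ be the integral closure in $k$ of the ring generated by all $\theta(x,y)$. Thus $A$ is the intersection of the valuation rings of $k$ for which $q$ satisfies the Cauchy–Schwarz inequality $v(\theta(x,y))\geq 0$.

**Theorem 1.** *In cases (O) and (U) the following are equivalent.*

1. *Every proper normal subgroup of $G$ is central.*
2. *$G/Z(G)$ is simple.*
3. *For every nontrivial valuation of $k$, the form $q$ is isotropic over the henselization.*
4. *$A=k$.*

So the construction of Dieudonné and Artin is the only obstruction to simplicity. This is a special case of a theorem valid for every anisotropic form.

For $x\neq 0$ and $\zeta\in F$ with $\zeta\bar\zeta=1$, let $\rho_{x,\zeta}$ be the isometry that multiplies $x$ by $\zeta$ and fixes $x^\perp$ pointwise. Put $s_x=\rho_{x,-1}$. For $c\in k^*$, the *elementary congruence subgroup* $E(c)\lhd G$ is generated by the following elements:

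* in case (O), all $(s_{x+y}s_x)^2$ with $x\perp y$ and $q(y)/q(x)\in c^2A$;
* in case (U), all $\rho_{x,\zeta}\rho_{y,\zeta}^{-1}$ with $\zeta=\frac{1+r}{1-r}$, $\bar r=-r$ and $r^2\in c^2A$.

**Theorem 2.** *Every noncentral normal subgroup of $G$ contains $E(c)$ for some $c\in k^*$.*

This is a form of the Margulis–Platonov conjecture for these groups over arbitrary fields.

**Corollary 3.** *Let $D$ be a quaternion division algebra over $k$, with norm-one group $D^1$. Then $D^1/\{\pm1\}$ is simple if and only if $D$ has no nontrivial valuation.*

**Corollary 4.** *The automorphism group of an octonion division algebra over $k$ is simple if and only if the algebra splits over the henselization of every nontrivial valuation of $k$.*

**Corollary 5.** *Let $k$ be the function field of a smooth projective surface $X$ over a finite field of odd characteristic, or over its algebraic closure. For a quaternion division algebra $D$ over $k$, the group $D^1/\{\pm1\}$ is simple if and only if $[D]\in\operatorname{Br}(X)$.*

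The proof of Theorem 2 uses no ergodic theory, arithmetic or finite group theory. In particular it gives a new, algebraic proof of Margulis's theorem in characteristic $\ne2$. We do not treat characteristic 2 or division algebras of higher degree, and we do not compute the quotients $G/E(c)$.

### The idea

Let $N$ be a normal subgroup and $W\subset V$ a plane. Consider the equivalence relation "$s_x$ and $s_y$ commute modulo $N$" on the projective line of $W$. Applying an element of $N$ and then projecting orthogonally to $W$ preserves every class (Lemma 4.2). These maps do not act as isometries of $W$, and together with rotations they produce *transvections* of $W$. The transvections replace the missing unipotent elements of $G$.

The principle that commutation modulo $N$ can detect valuations goes back to Segev and Rapinchuk; see [14]. Lemma 3.1 is akin to the work of Borevich and Koibaev on transvections in overgroups of nonsplit tori. The ring $A$ is a relative of Dress's ring generated by the elements $1/(1+t^2)$.

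**Notation.** For a quadratic field extension $L/k$, or a quaternion division algebra $L$, write $\nu(t)=t\bar t$. Let $L^1$ be the group of elements of norm one, and $L_0$ the space of elements of trace zero. The Cayley map
$$C(r)=(1+r)/(1-r)$$
is a bijection $L_0\to L^1\setminus\{-1\}$. We write $\pi_W$ for the orthogonal projection onto $W$.

In case (U), let $W$ be a $K$-plane. Then $k$ and the traceless skew-adjoint endomorphisms of $W$ span a quaternion division algebra $D_W$. Its nonzero elements are similitudes of $W$ with multiplier $\nu(t)=\det t$, and $D_W^1=SU(W)$; see [10, §4]. We regard $SU(W)$ as a subgroup of $SU(V)$.

## 2. The ring $A$

**Lemma 2.1.** *The ring $A$ has fraction field $k$. Let $f$ be a polynomial function over $k$ on $\operatorname{End}_k(V)^m$. Then there is $0\ne c\in A$ such that $cf$ maps $O(q_{k'})^m$ into $A(q_{k'})$, for every field $k'\supseteq k$ over which $q$ is anisotropic.*

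*Proof.* Take nonzero $x\perp y$ and put $a=q(y)/q(x)$. Then $\theta(x,x+ty)=4/(1+at^2)$ for $t\in k$. So the fraction field of $A$ contains every $at^2$, hence every square, hence all of $k$.

Choose an orthogonal $k$-basis $(e_i)$ with $q(e_i)\in A$. For $g\in O(q_{k'})$, the square of $2(ge_i,e_j)$ equals $\theta(ge_i,e_j)q(e_i)q(e_j)$. Hence $2(ge_i,e_j)\in A(q_{k'})$. Write $f$ in these coordinates and clear denominators. ∎

The lemma also applies to polynomials in orthogonal projections, because $1-2\pi_W\in O(q)$.

**Lemma 2.2.** *Conditions 3 and 4 of Theorem 1 are equivalent.*

*Proof.* Suppose $q$ is anisotropic over the henselization $k^h$ of a nontrivial valuation $v$. If $v(\theta(x,y))<0$, then $x,y$ are independent over $k$, and $T^2-T+\theta(x,y)^{-1}$ has a root in $k^h$. This gives an isotropic vector $x-ty$, a contradiction. Hence $A\subseteq\mathcal O_v\ne k$.

Conversely, suppose $A\neq k$, and choose a valuation ring with $A\subseteq\mathcal O_v\ne k$. If $\mathcal O_v[\frac12]\ne k$, replace $\mathcal O_v$ by this ring. Otherwise the multiples of $v(2)$ are cofinal in the value group, so we can replace $v$ by a coarsening of rank one. Thus $v(2)=0$ or $v$ has rank one. Assume that $x_0\in V\otimes k^h$ is isotropic.

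If $v$ has rank one, then $k$ is dense in $k^h$. Choose $y\in V$ with $(x_0,y)\ne0$. For $x\in V$ close to $x_0$ we get $v(\theta(x,y))<0$, a contradiction.

Let $v(2)=0$. For $0\neq x=\sum t_ie_i\in V$, written in an orthogonal basis, we have $\theta(x,e_i)=4t_i^2q(e_i)/q(x)$. Hence
$$v(q(x))\le\min_i v(t_i^2q(e_i)).$$
Since $k^h/k$ is immediate, we can choose $x\in V$ whose coordinates agree with those of $x_0$ up to factors congruent to 1 modulo the maximal ideal. This $x$ violates the inequality. ∎

Let $\mathbf G$ be the algebraic group $\mathbf{SO}(V)$ or $\mathbf{SU}(V)$. It is almost simple over $k$; in case (O) with $d=4$, the Galois group interchanges its two geometric factors. The group $\mathbf G(k)$ is Zariski dense [2, 18.3], and hence so is $G\supseteq[\mathbf G(k),\mathbf G(k)]$. The closure of a normal subgroup of $G$ is therefore a normal $k$-subgroup of $\mathbf G$. Since the natural representation is absolutely irreducible, we obtain:

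**(D)** *Every noncentral normal subgroup of $G$ is Zariski dense in $\mathbf G$ and spans $\operatorname{End}_F(V)$ over $F$. The centre of $G$ is finite and consists of scalars.*

**Lemma 2.3.** *Let $N\lhd G$ be noncentral. There is $0\ne c_1\in A$ with the following property. If $\ell:\operatorname{End}_F(V)\to F$ is linear and $v$ is a valuation of $F$ with $\ell(N)\subseteq\mathcal O_v$, then $c_1\ell(1)A\subseteq\mathcal O_v$.*

*Proof.* Choose a basis $(n_i)$ of $\operatorname{End}_F(V)$ inside $N$, with dual basis $(n_i^*)$. Computing the trace of conjugation by $u\in G$ gives
$$\operatorname{tr}(u)\operatorname{tr}(u^{-1})=\sum_i n_i^*(un_iu^{-1}).$$
Each map $X\mapsto n_i^*(X)\cdot1$ is a linear combination of the maps $X\mapsto n_jXn_l$. So there are constants $\alpha_{ijl}\in F$ with
$$\operatorname{tr}(u)\operatorname{tr}(u^{-1})\cdot1=\sum\alpha_{ijl}\;n_j\,un_iu^{-1}\,n_l\qquad(u\in G).$$
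Choose $0\ne c_1\in A$ such that all $c_1\alpha_{ijl}$ are integral over $A$.

Let $\ell$ and $v$ be given, with $\ell(1)\ne0$. Let $\alpha$ have least value among $1$ and the $\alpha_{ijl}$, and put $e=\ell(1)/\alpha$. Then $v(e)\ge0$. Applying $\ell$ to the last identity gives
$$v\big(e\operatorname{tr}(u)\operatorname{tr}(u^{-1})\big)\ge0\qquad(u\in G).\tag{1}$$
Put
$$\mathcal O'=\{a\in F: v(ea^m)\ge0\text{ for all }m\ge0\}.$$
This is a ring, since $v(a)\le v(b)$ implies $v(a+b)\ge v(a)$ and $v(ab)\ge v(a^2)$. It contains $\mathcal O_v$, so it is a valuation ring and is integrally closed.

We claim that each $\theta=\theta(x,y)$ lies in $\mathcal O'$. There is an isometry $u_0$ that has determinant 1 and trace $\theta-2$ on an $F$-plane $W\ni x,y$, and is trivial on $W^\perp$. In case (O), take $u_0=s_xs_y$. In case (U), write $y=tx$ with $t\in D_W$ and take $u_0=t/\bar t$.

For $m\ge1$ we have $u_0^{2m}\in G$, and $\operatorname{tr}(u_0^{\pm 2m})$ is a monic integer polynomial of degree $2m$ in $\theta$. If $v(\theta)<0$, then (1) gives $v(e\theta^{4m})\ge0$ for all $m$. This proves the claim.

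It follows that $c_1\alpha A\subseteq\mathcal O'$, and therefore $c_1\ell(1)A=e\,c_1\alpha A\subseteq\mathcal O_v$. ∎

## 3. From dilations to translations

Let $L/k$ be a quadratic field extension, and let $H$ be a group with $k^*\subseteq H\subseteq L^*$. For $r,r'\in L_0$ write
$$r\approx r'\iff(1+r)H=(1+r')H.$$
We attach three objects to $H$:
$$P=\{p\in L_0: r+p\approx r\text{ for all }r\in L_0\},\qquad R=\{a\in k:aP\subseteq P\},\qquad B=R[L^1].$$
Here $P$ is an additive group with $1+P\subseteq H$, and $R$ is a subring of $k$. The ring $B$ is the $R$-span of $L^1$. Since every $t/\bar t$ is a unit of $B$,
$$v(t)=v(\bar t)\quad\text{for every valuation $v$ of $L$ with }B\subseteq\mathcal O_v.\tag{2}$$

Call $(\lambda,b)\in k\times L_0$ *admissible* if $\lambda r+b\approx r$ for all $r\in L_0$.

**Lemma 3.1.**

(a) *If $(\lambda,b)$ is admissible, then $\lambda\in R$.*

(b) *If $(\lambda,0)$ is admissible, then $(\lambda^2-1)(B\cap L_0)\subseteq P$.*

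*Proof.* If $\lambda=0$, all elements of $L_0$ are equivalent, so $P=L_0$ and both statements hold. Assume $\lambda\ne0$.

(a) For $p\in P$ we have $(\lambda r+b)+\lambda p\approx r+p\approx r\approx\lambda r+b$. As $\lambda r+b$ runs through $L_0$, this shows $\lambda p\in P$.

(b) Let $\operatorname{Re}$ and $\operatorname{Im}$ be the projections of $L=k\oplus L_0$ onto its summands. The $k$-linear map $\phi=\operatorname{Re}+\lambda\operatorname{Im}$ satisfies $\phi(t)\in tH$ for all $t\in L^*$.

Fix $0\ne\delta\in L_0$ and $s=\alpha+\beta\ne0$, where $\alpha\in k$ and $\beta\in L_0$. Put
$$\mu=\frac{\phi(\delta s)}{\delta\phi(s)}=\frac{\lambda\alpha+\beta}{\alpha+\lambda\beta}.$$
Its components are
$$\mu_0=\operatorname{Re}\mu=\frac{\lambda\,\nu(s)}{\nu(\phi(s))}\neq 0,\qquad\mu_1=\operatorname{Im}\mu=\frac{(1-\lambda^2)\alpha\beta}{\nu(\phi(s))}.$$
For $r\in L_0$ we have $\delta r\in k$, so
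$$\phi(\delta s(1+r))=\delta\phi(s)(\mu+r).$$
Hence $\mu+r\in(1+r)H$, that is, $(r+\mu_1)/\mu_0\approx r$. Replacing $s$ by $\bar s$ gives $(r-\mu_1)/\mu_0\approx r$. Therefore
$$r+2\mu_1\approx(r+\mu_1)/\mu_0\approx r,$$
and $2\mu_1\in P$.

By (a), both $\lambda$ and $\mu_0^{-1}$ lie in $R$. So $P$ contains
$$2\lambda\mu_1/\mu_0=(1-\lambda^2)\operatorname{Im}(s/\bar s).$$
Every element of $L^1$ has the form $s/\bar s$, and $P$ is an $R$-module. Thus $(1-\lambda^2)\operatorname{Im}(B)\subseteq P$. ∎

**Lemma 3.2.** *If $r\in L_0$ is integral over $B$, then $8r\in B$.*

*Proof.* The ring $B$ is stable under conjugation, hence integral over $B_+=B\cap k$. So $r^2$ is integral over $B_+$. Let $M$ be the $B_+$-module $B\cap L_0$. For $y\in L_0$ and $\zeta=C(y)$ we have
$$\frac4{1-y^2}=2+\zeta+\bar\zeta\in B_+,\qquad\frac{4y}{1-y^2}=\zeta-\bar\zeta\in M.\tag{3}$$
It suffices to show that $8r\in M_{\mathfrak p}$ for each maximal ideal $\mathfrak p$ of $B_+$. Write $\Lambda=(B_+)_{\mathfrak p}$.

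Suppose $2\notin\mathfrak p$. Then $1-r^2$ is integral over $\Lambda$ and its inverse lies in $\Lambda$. So $1-r^2\in\Lambda$, and (3) gives $r\in M_{\mathfrak p}$.

Suppose $2\in\mathfrak p$. The ring $T=\Lambda[r^2]$ is finite over $\Lambda$, so 2 lies in its Jacobson radical. For $y\in Tr$, the element $z=8y/(1-4y^2)$ therefore lies in $8Tr$. It also lies in $M$, by (3). Hence $8y=z-4y^2z\in M+32\,Tr$. So the finitely generated $\Lambda$-module $(8Tr+M_{\mathfrak p})/M_{\mathfrak p}$ equals four times itself. It vanishes by Nakayama's lemma. ∎

## 4. Orthogonal groups

Assume case (O). We work in the Clifford algebra, where $x^2=q(x)$ for $x\in V$. Let $\Gamma$ be the group generated by the nonzero vectors, and put $S=[\Gamma,\Gamma]\subseteq\operatorname{Spin}(V)$. The homomorphism $\Gamma\to O(V)$, $x\mapsto s_x$, maps $S$ onto $G$ with kernel $\{\pm1\}$. An even element $\gamma$ acts by $\gamma(x)=\gamma x\gamma^{-1}$.

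For a plane $W\subset V$, the products $xy$ with $x,y\in W$ form a quadratic field $L_W$. We have $\overline{xy}=yx$ and $xt=\bar tx$ for $t\in L_W$. The plane $W$ is a one-dimensional $L_W$-space under left multiplication. For $t=xy\neq 0$ we have $t/\bar t=xyx^{-1}y^{-1}$, so $L_W^1\subseteq S$.

Call $N\lhd S$ *noncentral* if its image in $G$ is noncentral.

**Theorem 4.1.** *Let $N\lhd S$ be noncentral. There is $c\in k^*$ such that $C(r)\in N$ for every plane $W$ and every $r\in(L_W)_0$ with $r^2\in c^2A$.*

This implies Theorem 2 in case (O). Indeed, for $x\perp y$ and $r=yx^{-1}$ we have $r^2=-q(y)/q(x)$, and $C(r)$ maps to $(s_{x+y}s_x)^2$.

Call a plane $W$ *good for $N$* if its nonzero vectors normalize $N$. Put
$$H_W=\{t\in L_W^*:t/\bar t\in N\},$$
and let $P_W,R_W,B_W$ be the objects attached to $H_W$ in §3.

**Lemma 4.2.** *Let $W$ be good for $N$. Let $n\in N$ and $x\in W$, and suppose $w=\pi_W(n(x))\ne0$. Then $w\in H_W\,x$.*

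*Proof.* Choose $0\ne y\in W$ orthogonal to $w$. Then $y$ is orthogonal to $nxn^{-1}$, so these two vectors anticommute. Computing modulo $N$ in the normalizer of $N$, we get $yx\equiv-xy$.

The element $wy$ anticommutes with every vector of $W$. Hence
$$wxy\equiv-wyx=xwy.$$
So $wx\equiv xw$, which says that $wx\in H_W$. Since $x^{-1}\in k^*x$, the lemma follows. ∎

**Lemma 4.3.** *Let $W$ be good for $N$, let $0\ne p\in W$ and $n\in N$, and put*
$$\lambda=\frac{2\,q(\pi_W(n(p)))}{q(p)}-1.$$
*Then $\lambda\in R_W$ and $(\lambda^2-1)(B_W\cap(L_W)_0)\subseteq P_W$.*

*Proof.* Put $p'=n(p)$ and $w=\pi_W(p')$. If $w=0$, then $\lambda=-1$ and there is nothing to prove. Otherwise choose $0\ne y\in W$ orthogonal to $w$. For $x\in W$ we have
$$\pi_Ws_{p'}(x)=x-\frac{2(x,w)}{q(p)}w.$$
So the endomorphism $\phi=\pi_Ws_{p'}s_w$ of $W$ fixes $y$ and multiplies $w$ by $\lambda$.

Write $\phi=\pi_W\circ(s_{p'}s_p)\circ(s_ps_w)$. By Lemma 4.2, $t=pw$ lies in $H_W$. The rotation $s_ps_w$ acts on $W$ as multiplication by $t/\bar t=t^2/\nu(t)\in H_W$. The rotation $s_{p'}s_p$ is the image of
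$$p'p^{-1}=n\cdot pn^{-1}p^{-1}\in N.$$
By Lemma 4.2 again, $\phi(x)\in H_Wx$ whenever $\phi(x)\ne0$.

For $r\in(L_W)_0$ we have $ry\in kw$, so $\phi((1+r)y)=(1+\lambda r)y$. Thus $(\lambda,0)$ is admissible, and Lemma 3.1 applies. ∎

**Proposition 4.4.** *Let $N\lhd S$ be noncentral. There is $c\in k^*$ such that the conclusion of Theorem 4.1 holds for all planes that are good for $N$.*

*Proof.* Let $c_1$ be the constant of Lemma 2.3 for the image of $N$ in $G$.

*Step 1: for every good plane $W$, the set $4c_1A$ is integral over $B_W$.* Let $v$ be a valuation of $L_W$ with $B_W\subseteq\mathcal O_v$. Fix $0\ne p\in W$. For $n\in N$ put $z=\pi_W(n(p))\,p^{-1}$. By Lemma 4.3, $2z\bar z=\lambda+1\in B_W$. So (2) gives $v(2z)=v(2\bar z)\ge0$.

The functional $\ell(X)=4(Xp,p)/q(p)$ takes the value $2(z+\bar z)\in\mathcal O_v$ at the image of $n$. Lemma 2.3 gives $4c_1A\subseteq\mathcal O_v$. As $v$ was arbitrary, Step 1 follows.

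*Step 2: an identity independent of $W$.* Let $Y\subset\operatorname{End}(V)^2$ be the closed subvariety of pairs $(\pi_1,\pi_2)$ of self-adjoint idempotents of ranks 1 and 2 with $\pi_2\pi_1=\pi_1$. For $g\in\mathbf G$ define a function on $Y$ by
$$\lambda_g=2\operatorname{tr}(\pi_2\,g\pi_1g^{-1})-1.$$
At the point $(\pi_{kp},\pi_W)$, the value of $\lambda_n$ is the scalar $\lambda$ of Lemma 4.3.

Fix a point of $Y(\bar k)$. The function $g\mapsto\lambda_g$ takes the value $1$ at $g=1$. It takes the value $-1$ at any $g$ that moves $\operatorname{im}\pi_1$ into $\ker\pi_2$, and such $g$ exist over $\bar k$. Since $\mathbf G$ is connected, $\lambda_g^2-1$ is not identically zero in $g$. By (D), it is nonzero for some element of $N$.

So the functions $\lambda_n^2-1$, for $n\in N$, have no common zero on $Y(\bar k)$. The Nullstellensatz gives $n_i\in N$ and polynomials $f_i$ over $k$ with
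$$1=\sum_i(\lambda_{n_i}^2-1)f_i\quad\text{on }Y.$$
By Lemma 2.1 there is $c_2\ne0$ such that every $c_2f_i$ maps $Y(k)$ into $A$.

*Step 3.* Put $c=32c_1c_2$. Let $W$ be good, and let $r\in(L_W)_0$ satisfy $r^2\in c^2A$. Evaluate all functions at $(\pi_{kp},\pi_W)$. Then $(f_ir/8)^2\in4c_1A$, so $f_ir/8$ is integral over $B_W$. By Lemma 3.2, $f_ir\in B_W$. Lemma 4.3 now gives
$$r=\sum_i(\lambda_{n_i}^2-1)f_ir\in P_W.$$
Hence $1+r\in H_W$, which means that $C(r)\in N$. ∎

*Proof of Theorem 4.1.* We first find a plane rotation in $N$. By (D), there are $n\in N$ and $x\in V$ such that $x,n(x),n^2(x)$ span a space $U$ of dimension 3. Put $W'=\langle x,n(x)\rangle$ and choose $u\in L_{W'}^1\setminus\{\pm1\}$.

The element $g=nun^{-1}u^{-1}$ lies in $N$ and in the even Clifford algebra of $U$. It is not a scalar, because $n(W')\ne W'$. Every bivector in dimension 3 is decomposable, so $g\in L_{W_1}^1\setminus\{\pm1\}$ for some plane $W_1$.

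Let $N_1\subseteq N$ be the normal closure of $g$ in $S$. It is noncentral. Every nonzero vector of $W_1$ conjugates $g$ to $\bar g=g^{-1}$, so $W_1$ is good for $N_1$. The normalizer of $N_1$ in $\Gamma$ contains $[\Gamma,\Gamma]$ and is therefore normal in $\Gamma$. Hence all planes $\gamma W_1\gamma^{-1}$, for $\gamma\in\Gamma$, are good for $N_1$.

Apply Proposition 4.4 to $N_1$, and choose $0\ne r\in(L_{W_1})_0$ with $r^2\in c^2A$. All $\Gamma$-conjugates of $C(r)$ then lie in $N_1$. They generate a noncentral subgroup $N_2\subseteq N$ that is normal in $\Gamma$. Every plane is good for $N_2$, so Proposition 4.4 applied to $N_2$ finishes the proof. ∎

Let $D$ be a quaternion division algebra, and take $V=D_0$ with $q=\nu$. The even Clifford algebra is $D$, and the fields $L_W$ are its quadratic subfields. Hence $S=D^1$. Writing $A_D=A(\nu|_{D_0})$, we obtain:

**Corollary 4.5.** *Let $N\lhd D^1$ with $N\not\subseteq\{\pm1\}$. There is $c\in k^*$ such that $C(a)\in N$ for all $a\in D_0$ with $a^2\in c^2A_D$.*

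## 5. Unitary groups

Assume case (U), and let $N\lhd SU(V)$ be noncentral. Note that $U(V)=SU(V)\cdot\{\rho_{z,\zeta}:\zeta\in K^1\}$ for every $z\ne0$.

### 5.1. Reduction to $N\lhd U(V)$

Suppose $d=2$. By Corollary 4.5, $N$ contains a noncentral subgroup normalized by $D_V^*$. This subgroup is normal in $U(V)$, because $U(V)\subseteq K^*D_V^*$.

Suppose $d\ge3$. Choose $n\in N$ and $x\in V$ with $nx\notin Kx$, and choose $\zeta\in K^1$ with $\zeta^d\ne1$. The commutator of $n$ with $\zeta^{-1}\rho_{x,\zeta^d}\in SU(V)$ is
$$g=\rho_{nx,\zeta^d}\,\rho_{x,\zeta^d}^{-1}\in N.$$
It is nontrivial and fixes a vector $z\ne0$. So it is not scalar, and it commutes with all $\rho_{z,\xi}$. Its normal closure in $SU(V)$ is therefore noncentral and normal in $U(V)$.

We may thus assume $N\lhd U(V)$. Write $\equiv$ for congruence modulo $N$. For nonzero $x,y\in V$ put
$$H(x,y)=\{t\in K^*:\rho_{x,t/\bar t}\equiv\rho_{y,t/\bar t}\}.$$
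This is a group containing $k^*$, and it depends only on the lines $Kx$ and $Ky$. For $n,n'\in N$ we have
$$H(nx,n'y)=H(x,y),\qquad H(x,y)\cap H(y,z)\subseteq H(x,z).\tag{4}$$

### 5.2. A first dilation

**Lemma 5.1.** *Each $H(x,y)$ is strictly larger than $k^*$ and has an admissible pair $(\lambda,0)$ with $\lambda^2\ne1$.*

*Proof.* Let $A_K$ be the ring generated by the traces of the elements of $K^1$. By (3), it is also generated by the elements $4/(1-r^2)=\theta(x,(1+r)x)$ with $r\in K_0$. So $A_K\subseteq A$, and $A_K$ has fraction field $k$, as in Lemma 2.1.

Call a subgroup $H\subseteq K^*$ *open* if there is $c\in k^*$ such that $1+r\in H$ for all $r\in K_0$ with $r^2\in c^2A_K$. The intersection of two open subgroups is open.

*Step 1: if $W$ is a $K$-plane and $N\cap SU(W)$ is infinite, then $H(x,y)$ is open for all nonzero $x,y\in W$.*

Write $D=D_W$. For $m\in D_0$, choose $0\ne u\in D_0$ orthogonal to $m$. Then $4/\nu(1+m)=\theta(u,u+mu)\in A_D$. Since $K$ embeds in $D$, this also gives $A_K\subseteq A_D$.

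Let $0\neq r\in K_0$. Let $a\in D_0$ act as $r$ on $Kx$ and as $-r$ on the orthogonal line in $W$. Define $b$ in the same way from $y$. On $W$ we have $\rho_{x,C(r)}=(1-r)^{-1}(1+a)$, and therefore
$$\rho_{x,C(r)}\rho_{y,C(r)}^{-1}=(1+a)(1+b)^{-1}=C(e),\qquad e=(a-b)(2+a+b)^{-1}\in D_0.$$
Here $\nu(a-b)=-r^2(2-\tau)$ with $\tau\in k$ and $\tau^2=\theta(a,b)$, so $\tau\in A_D$. With $m=(a+b)/2$ we get
$$16e^2=r^2(2-\tau)\cdot\frac4{\nu(1+m)}\in r^2A_D.$$
Step 1 now follows from Corollary 4.5.

*Step 2: every $H(x,y)$ is open.* Fix $x$, and let $X$ consist of $0$ and all $y$ such that $H(x,y)$ is open. This set is closed under scalars and contains $Nx$.

If $y,z\in X$ are independent, then $H(y,z)$ is open by (4). The elements $\rho_{y,\zeta}\rho_{z,\zeta}^{-1}$ are distinct for distinct $\zeta$, so $N\cap SU(Ky+Kz)$ is infinite. By Step 1 and (4), $y+z\in X$. Thus $X$ is a subspace, and $X=V$ by (D). In particular $H(x,y)\neq k^*$.

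*Step 3.* Let $H\supseteq k^*$ be open with constant $c$. Choose $s\in K_0$ with $s^2\in16cA_K$ such that $\mu=1-s^2$ satisfies $\mu^4\ne1$. Then
$$4(\mu-\mu^{-1})=(\mu-1)(4+4/\mu)\in16cA_K.$$
For $r\in K_0$ and $\zeta=C(\mu r)$ we have
$$(1+\mu^2r)(1-r)=(1-\mu^2r^2)(1+r'),\qquad r'=\tfrac14(\mu-\mu^{-1})(\zeta-\bar\zeta).$$
Since $(\zeta-\bar\zeta)^2\in A_K$, we have $r'^2\in c^2A_K$, and so $1+r'\in H$. Thus $(\mu^2,0)$ is admissible. ∎

### 5.3. Enough multipliers

Put
$$\kappa(x,y)=\frac{\nu(h(x,y))}{q(x)q(y)}.$$
In the next two lemmas, $P,R,B$ are the objects attached to $H(x,y)$ in §3.

**Lemma 5.2.** *Suppose $\rho_{x,\eta}\equiv\rho_{y,\eta}$, and put $\varepsilon=\nu(\eta-1)$. Then $\varepsilon\,\kappa(x,ny)\in R$ for all $n\in N$.*

*Proof.* By (4) we may assume $n=1$. If $Kx=Ky$, then $R=k$. So let $W=Kx+Ky$ be a plane, and write $\kappa=\kappa(x,y)$. Put
$$z=\rho_{y,\eta}x=x+\beta y,\qquad\beta=(\eta-1)\frac{h(y,x)}{q(y)},\qquad y'=\rho_{x,\eta}y.$$
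Conjugating by $\rho_{x,\eta}\equiv\rho_{y,\eta}$ shows that
$$\rho_{z,\xi}\equiv\rho_{x,\xi}\quad\text{and}\quad\rho_{y',\xi}\equiv\rho_{y,\xi}\qquad(\xi\in K^1).\tag{5}$$
Also $\kappa(x,z)=\nu(1+(\eta-1)\kappa)=\kappa(y,y')$.

Let $r\in K_0$. Put $\omega=(1+r)/2$ and $\zeta=1-\omega^{-1}=-C(r)^{-1}$, so that
$$\rho_{x,\zeta}(u)=u-\frac{h(x,u)}{\omega\,q(x)}\,x.$$
We shall factor $g=\rho_{x,\zeta}\rho_{y,\zeta}^{-1}$ in a second way.

Since $1\ne g\in D_W^1$, the map $1-g$ is a similitude of $W$. Define $e\in W$ by $(1-g)e=z$. Comparing the coefficients of $y$ and of $x$ gives
$$h(y,e)=\bar\omega\beta\,q(y),\qquad h(x,e)=\omega\,q(x)+\beta\,h(x,y).$$
Using $q(z)=q(x)$, we find
$$\frac{h(z,e)}{q(z)}=\omega+(\eta-1)\kappa+\varepsilon\kappa\,\bar\omega=\frac{1+r'}2,\qquad r'=(1-\varepsilon\kappa)r+\kappa(\eta-\bar\eta).$$
Put $\xi=-C(r')^{-1}$. Then $\rho_{z,\xi}e=e-z=ge$. So $\rho_{z,\xi}^{-1}g$ fixes $e$ and $W^\perp$, and it has determinant $\xi^{-1}$. Hence
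$$g=\rho_{z,\xi}\,\rho_{z',\xi}^{-1},\qquad\text{where }0\ne z'\in W,\ z'\perp e.\tag{6}$$

Choose $0\ne y_0\in W$ orthogonal to $y$. The similitude $1-g$ maps $Ky_0$ to $Kx$ and $e$ to $z$. Therefore
$$\kappa(y,z')=\kappa(y_0,e)=\kappa(x,z)=\kappa(y,y').$$
Writing $y'$ and $z'$ in the orthogonal basis $y,y_0$, we see that some $\rho_{y,\chi}$ maps $Ky'$ to $Kz'$. By (5), it follows that $\rho_{z',\xi}\equiv\rho_{y,\xi}$.

Now (5) and (6) give $\rho_{x,\zeta}\rho_{y,\zeta}^{-1}\equiv\rho_{x,\xi}\rho_{y,\xi}^{-1}$, that is, $\rho_{x,\zeta/\xi}\equiv\rho_{y,\zeta/\xi}$. Since $\zeta/\xi=C(r')/C(r)$, this says that $r'\approx r$. It holds for every $r$, so $1-\varepsilon\kappa\in R$ by Lemma 3.1(a). ∎

Fix $\delta=\zeta_0-\bar\zeta_0\ne0$ with $\zeta_0\in K^1$. Then $\delta\in B$ and $\delta^2\in A$.

**Lemma 5.3.** *For each pair $x,y$ there is $f\in k^*$ with $fA\delta\subseteq P$.*

*Proof.* By (D) and (4), we may replace $y$ by a multiple of some $ny$ and assume $h(x,y)=1$. By Lemma 5.1 we can apply Lemma 5.2 with some $\varepsilon\ne0$.

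Choose $0\ne a\in A_K$ with $a\,q(x)q(y)/\varepsilon\in A_K$, and put $\ell(X)=a\,h(x,Xy)$. Since $A_K\subseteq B$, Lemma 5.2 gives $\nu(\ell(n))\in B$ for all $n\in N$. By (2), $\ell(N)$ lies in every valuation ring of $K$ that contains $B$.

By Lemma 2.3, $ac_1A$ is integral over $B$. By Lemma 3.2, $8ac_1A\delta\subseteq B$. With $\lambda$ as in Lemma 5.1, Lemma 3.1(b) shows that $f=8ac_1(\lambda^2-1)$ works. ∎

### 5.4. Proof of Theorem 2 in case (U)

It remains to make $f$ independent of $x$ and $y$. We do so by applying Lemma 5.3 to the generic pair of lines.

Let $Y$ be the affine $k$-variety of pairs of self-adjoint idempotents of rank one in $\operatorname{End}_K(V)$. Over $\bar k$ it is the variety of pairs of rank-one idempotent $d\times d$ matrices. So it is smooth, geometrically irreducible, and homogeneous under $\mathbf G\times\mathbf G$. Put $k'=k(Y)$ and $V'=V\otimes_kk'$.

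Each point of $Y(k)$ is smooth, so it is the centre of a valuation ring $\mathcal O\supseteq k$ of $k'$ with residue field $k$. On a primitive vector of $V\otimes\mathcal O$ the form $q$ takes a unit value. Hence $q_{k'}$ is anisotropic, and
$$V\otimes\mathcal O=\{z\in V':q(z)\in\mathcal O\}.$$
Reduction therefore defines a homomorphism $U(V')\to U(V)$ that is the identity on $U(V)$. It maps the normal closure $N'$ of $N$ in $U(V')$ into $N$.

The generic point of $Y$ is a pair of projections onto lines spanned by vectors $x,y\in V'$. Form $H(x,y)$ and $P'$ with respect to $N'$, and put $A'=A(q_{k'})\supseteq A$. Lemma 5.3 over $k'$ gives $fA'\delta\subseteq P'$ for some $f\ne0$. By Lemma 2.1, $k[Y]\subseteq k^*A'$. So we may clear the denominator of $f$ and assume $f\in k[Y]$.

Each $(n,n')\in N\times N$ acts on $Y$ and induces a $k$-automorphism $\sigma$ of $k'$. This automorphism preserves $A'$ and $N'$, and it carries the lines of $x,y$ to those of $nx,n'y$. By (4) it preserves $H(x,y)$, and hence $P'$. Thus $\sigma(f)A'\delta\subseteq P'$.

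By (D) and homogeneity, the functions $\sigma(f)$ have no common zero on $Y(\bar k)$. So $1=\sum g_i\,\sigma_i(f)$ for some $g_i\in k[Y]$. Choose $c\in k^*$ with all $cg_i\in A'$. Then $cA'\delta\subseteq P'$. In particular,
$$\rho_{x,C(r)}\,\rho_{y,C(r)}^{-1}\in N'\qquad\text{for all }r\in cA\delta.$$
Reducing at an arbitrary point of $Y(k)$, we obtain the same statement for $N$ and all nonzero $x,y\in V$.

Finally, let $r\in K_0$ with $r^2\in(c\delta^2)^2A$. Then $r/(c\delta)\in k$ has its square in $A$, so $r\in cA\delta$. Hence $E(c\delta^2)\subseteq N$. ∎

## 6. Simplicity

For $e\in k^*$ define the principal congruence subgroup
$$\Delta(e)=\{g\in O(q):\ q(gz-z)\in e\,q(z)A\ \text{ for all }z\in V\}.$$
If $A\subseteq\mathcal O_v$, then $v(q(x+y))\ge\min(v(q(x)),v(q(y)))$. Since $A$ is the intersection of these valuation rings, $\Delta(e)$ is a normal subgroup of $O(q)$. If $A\ne k$, then $\bigcap_e eA=0$, and so $\bigcap_e\Delta(e)=1$.

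Suppose a subspace $W\subseteq V$ is a vector space over a quadratic field $L$, with $q(tz)=\nu(t)q(z)$ for $t\in L$ and $z\in W$. Let $g$ act as $C(r)$ on $W$ and trivially on $W^\perp$. For $0\neq z\in V$ we have
$$\frac{q(gz-z)}{q(z)}=-\frac{r^2}4\cdot\frac4{1-r^2}\cdot\frac{4q(\pi_Wz)}{q(z)}.$$
The last two factors are values of $\theta$, so they lie in $A$. Therefore
$$r^2\in c^2A\ \Longrightarrow\ g\in\Delta(c^2/4).\tag{7}$$
Applying this to $s_{x+y}s_x$ and to $\rho_{x,C(r)}$ gives $E(c)\subseteq\Delta(c^2/4)$.

**Proof of Theorem 1.** The implication $1\Rightarrow2$ is clear, and $3\Leftrightarrow4$ is Lemma 2.2.

$2\Rightarrow4$. Each $E(c)$ is infinite, because $A$ has fraction field $k$. If $G/Z(G)$ is simple, then $E(c)Z(G)=G$. So $1\ne[G,G]\subseteq E(c)\subseteq\Delta(c^2/4)$ for all $c$. Every $\Delta(e)$ contains some $\Delta(c^2/4)$, so this forces $A=k$.

$4\Rightarrow1$. By Theorem 2 it suffices to show that $E(c)=G$ when $A=k$. In case (O), $E(c)$ then contains all commutators of two reflections, and these generate $\Omega(V)$.

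In case (U), $\rho_{x,\zeta}$ and $\rho_{y,\zeta}$ are congruent modulo $E(c)$ for all $\zeta\ne-1$. Taking products, the same holds for $\zeta=-1$. The maps $\rho_{y,\zeta}$ generate $U(V)$ [6], so every $g\in U(V)$ is congruent to $\rho_{x,\det g}$. Hence $E(c)=SU(V)$. ∎

**Proof of Corollary 3.** We have $D^1/\{\pm1\}\cong\Omega(D_0)$. The form $\nu|_{D_0}$ is isotropic over a field exactly when $D$ splits over it. A valuation of $k$ extends to $D$ exactly when $D$ remains a division algebra over the henselization [12]. Now apply Theorem 1. ∎

**Proof of Corollary 4.** Let $\mathbb O$ be the algebra, $q$ its norm form, and $J=\operatorname{Aut}(\mathbb O)$. We use the following facts from [7] and [16, Ch. 1–2].

* $J$ is the group of $k$-points of a connected simple algebraic group with trivial centre.
* The pointwise stabilizer $J_K$ of a quadratic subfield $K$ is $SU(K^\perp)$, for a hermitian form of rank 3 with $h(x,x)=q(x)$.
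* The pointwise stabilizer of a quaternion subalgebra $Q$ is $Q^1$. On $\mathbb O=Q\oplus Qa$ it acts by $x+ya\mapsto x+(uy)a$.
* Any two elements of $\mathbb O$ lie in a quaternion subalgebra.

Suppose $\mathbb O$ stays a division algebra over the henselization of some nontrivial valuation. Then $A(q)\ne k$, by Lemma 2.2. The normal subgroups $J\cap\Delta(e)$ have trivial intersection. Each is nontrivial, by (7) applied to $u=C(r)\in Q^1$. So $J$ is not simple.

Suppose $\mathbb O$ splits over every such henselization. There $q$ is hyperbolic, so its six-dimensional subforms are isotropic. By Theorem 1, no $J_K$ has a proper noncentral normal subgroup.

Let $1\ne N\lhd J$. Then $N$ is Zariski dense, so it contains an element $g$ with $g^3\ne1$. As a rotation of the seven-dimensional space of pure octonions, $g$ fixes a nonzero vector. So $g$ lies in some $J_K$, and it is noncentral there. Hence $J_K\subseteq N$.

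For any other quadratic subfield $K'$, the group $J_K\cap J_{K'}$ contains some $Q^1$ and is infinite. So $J_{K'}\subseteq N$ as well. Every element of $J$ lies in some $J_{K'}$, and therefore $N=J$. ∎

**Proof of Corollary 5.** We use standard facts about Brauer groups [5]. If $[D]\notin\operatorname{Br}(X)$, then by purity $D$ ramifies along a curve of $X$. It does not split over the corresponding henselization.

Let $[D]\in\operatorname{Br}(X)$, and let $v$ be a nontrivial valuation of $k$. It is trivial on the constant field, so it has a centre on $X$. This centre is a closed point or the generic point of a curve. The Brauer groups of closed points and of smooth projective curves vanish over our constant fields. Hence the pullback of $[D]$ to $\mathcal O_v^h$ is trivial on the residue field, and so is trivial. Thus $D$ splits over every such henselization, and Theorem 1 applies. ∎

**Remark (global fields).** Let $k$ be a global field of characteristic $\ne2$, and let $\Sigma$ be the finite set of nonarchimedean places at which $D$ ramifies. The proof of Lemma 2.2 gives $A_D=\bigcap_{v\in\Sigma}\mathcal O_v$. Corollary 4.5 then says that every noncentral normal subgroup of $D^1$ is open in the $\Sigma$-adic topology. This is Margulis's theorem [11], which includes Kneser's conjecture.

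## References

1. E. Artin, *Geometric Algebra*, Interscience, 1957.
2. A. Borel, *Linear Algebraic Groups*, 2nd ed., Springer, 1991.
3. L. Bröcker, Zur orthogonalen Geometrie über pythagoreischen Körpern, *J. reine angew. Math.* 268/269 (1974), 68–77.
4. P.-E. Caprace, Finite and infinite quotients of discrete and indiscrete groups, arXiv:1709.05949.
5. J.-L. Colliot-Thélène and A. Skorobogatov, *The Brauer–Grothendieck Group*, Springer, 2021.
6. J. Dieudonné, *La géométrie des groupes classiques*, 3rd ed., Springer, 1971.
7. N. Jacobson, Composition algebras and their automorphisms, *Rend. Circ. Mat. Palermo* 7 (1958), 55–80.
8. R. P. Johnson, Orthogonal groups of local anisotropic spaces, *Amer. J. Math.* 91 (1969), 1077–1105.
9. M. Kneser, Orthogonale Gruppen über algebraischen Zahlkörpern, *J. reine angew. Math.* 196 (1956), 213–220.
10. L. Kramer and M. J. Stroppel, Hodge operators and exceptional isomorphisms between unitary groups, arXiv:2208.11044.
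11. G. A. Margulis, On the multiplicative group of a quaternion algebra over a global field, *Soviet Math. Dokl.* 21 (1980), 780–784.
12. P. Morandi, The Henselization of a valued division algebra, *J. Algebra* 122 (1989), 232–243.
13. V. Platonov and A. Rapinchuk, *Algebraic Groups and Number Theory*, Academic Press, 1994.
14. A. Rapinchuk, Y. Segev and G. Seitz, Finite quotients of the multiplicative group of a finite dimensional division algebra are solvable, *J. Amer. Math. Soc.* 15 (2002), 929–978.
15. Y. Segev and G. Seitz, Anisotropic groups of type $A_n$ and the commuting graph of finite simple groups, *Pacific J. Math.* 202 (2002), 125–225.
16. T. A. Springer and F. D. Veldkamp, *Octonions, Jordan Algebras and Exceptional Groups*, Springer, 2000.
17. J. Tits, Algebraic and abstract simple groups, *Ann. of Math.* 80 (1964), 313–329.
18. *Kneser–Tits over fields of cohomological dimension ≤ 2* (with an appendix by A. Bouthier and F. Scavia), arXiv:2611.27803.
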